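# Word automatic abelian groups: classification, isomorphism, and the presentations of the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all abelian groups that have an automatic presentation and prove that their isomorphism problem is decidable. We also prove that every automatic presentation of $(\mathbb Z,+)$ is equivalent to a Pisot numeration system. In particular, the order of $\mathbb Z$ is regular in every such presentation. All three results come from a linearisation theorem for arbitrary automatic presentations of abelian groups.

## 1. Introduction

An *automatic presentation* (FA-presentation) of a group names its elements by the words of a regular language, so that equality and the graph of the operation are recognised by synchronous finite automata. A group with such a presentation is *word automatic*. A relation is *regular* in a presentation if a synchronous automaton recognises it.

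### Previous results

Khoussainov, Nies, Rubin and Stephan [KNRS] showed that word automatic abelian groups have finite torsion-free rank. Tsankov [T] used Freiman's theorem to exclude $\mathbb Q$, $\mathbb Q/\mathbb Z$ and related groups. Braun and Strüngmann [BS] extended his method: a torsion-free word automatic abelian group is an extension of some $\mathbb Z^r$ by a finite direct sum of Prüfer groups. This leaves uncountably many candidates for a countable class. Nies and Semukhin [NSe] constructed indecomposable examples of rank at least two. The complexity of the isomorphism problem was unknown [LB, Question 5.1; NSt].

The presentations of $\mathbb Z$ were not understood either. There is a presentation of $\mathbb Z$ with successor in which $\mathbb N$ is not regular [KRS], and one of $(\mathbb Z^2,+)$ in which no nontrivial cyclic subgroup is regular [NSe]. Whether the order is regular in every presentation of $(\mathbb Z,+)$ was open [JKSTZ, BJKS]. Berdinsky, Jain, Khoussainov and Stephan [BJKS] proved that word lengths in any two presentations of $(\mathbb N,+)$ are linearly related, and asked whether this holds for $(\mathbb Z,+)$.

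### New results

Call a subspace of $\mathbb Q_p^r$ *algebraic* if it is spanned by vectors whose coordinates are algebraic over $\mathbb Q$. Let $V=(V_p)$ be a family of algebraic subspaces $V_p\subseteq\mathbb Q_p^r$, one for each prime, with all but finitely many equal to zero. Put
$$H(V)=\{x\in\mathbb Q^r : x\in \mathbb Z_p^r+V_p\text{ for every }p\}.$$

**Theorem A.** *An abelian group is word automatic if and only if it is isomorphic to*
$$B\oplus C\oplus H(V),$$
*where $B$ is countable of bounded exponent, $C$ is a finite direct sum of Prüfer groups, and $V$ is as above. Up to isomorphism, the groups $H(V)$ are exactly those generated by the terms of a linear recurrence sequence in some $\mathbb Q^r$.*

**Theorem B.** *There is an algorithm that decides whether two given automatic presentations of abelian groups present isomorphic groups.*

A *Pisot number* is a real algebraic integer $\theta>1$ whose other conjugates have modulus less than $1$. A *Pisot system* for $\theta$ is an integer sequence $1=U_0<U_1<\cdots$ satisfying the recurrence whose characteristic polynomial is the minimal polynomial of $\theta$. A relation on $\mathbb N$ is *$U$-recognisable* if it is regular when numbers are written by their greedy expansions $\sum c_nU_n$. Every Pisot number has a power that admits a Pisot system (see §4).

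**Theorem C.** *In every automatic presentation of $(\mathbb Z,+)$ the following hold.*

1. *The order $<$ is regular.*
2. *There is a Pisot number $\theta$ such that, for every Pisot system $U$ for a power of $\theta$, the regular relations on $\mathbb N$ are exactly the $U$-recognisable ones.*
3. *For some $\kappa>0$, the shortest name of $x\ne0$ has length $\kappa\log|x|+O(1)$.*

By (3), the compressibility rate of one presentation relative to another, in the sense of [BJKS], is $(\kappa_0/\kappa)n+O(1)$, where $\kappa$ and $\kappa_0$ are the respective constants. This answers their question. Theorem C also applies to presentations of $(\mathbb N,+)$, by adding a sign.

We deduce Cobham's theorem for arbitrary presentations (Corollary 4.1) and answer two further questions recorded in [LB, NSt] (Corollaries 3.2 and 3.3).

## 2. Linearisation

### Conventions

The alphabet $\Sigma$ has at least two letters, including a blank $\diamond$. We pad names with infinitely many blanks, so they lie in the set $\Omega$ of eventually blank sequences $x=x_0x_1\cdots$. We write $\operatorname{len}(x)$ for the length without trailing blanks, and $x=x_{<n}x_{\ge n}$ for the cut after $n$ letters. Automata are deterministic, and trailing blanks do not affect acceptance. A function is *automatic* if its graph is regular.

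We use three standard facts [KN, KNRS].

**(F1)** Regular relations are effectively closed under first-order definitions. These definitions may use prefixes, comparison of lengths and lexicographic order. By keeping only length-lexicographically least names, we may identify a presented group with a subset of $\Omega$.

**(F2)** If the graph of $f$ has an automaton with $q$ states, then $\operatorname{len} f(x_1,\dots,x_k)\le\max_i\operatorname{len}(x_i)+q$.

**(F3)** The ranks of the free abelian subgroups of a word automatic group are bounded. In a presentation of $\mathbb Z$, the integers in $[0,2^m)$ have length $O(m)$.

To see (F3), let $g_1,\dots,g_r$ be a basis of such a subgroup. Each $\sum c_ig_i$ with $0\le c_i<2^m$ is obtained by $m$ applications of $(x,y)\mapsto 2x+y$, with $y$ a subset sum of the $g_i$. By (F2), these $2^{rm}$ elements have length at most $qm+O(1)$, where $q$ depends only on the presentation. Hence $2^r\le|\Sigma|^q$.

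For the rest of this section, $G\subseteq\Omega$ is a presented abelian group, $G_n=\{x\in G:\operatorname{len}(x)\le n\}$, and $\mathcal M$ is an automaton for $\{(x,y,z)\in G^3:x+y=z\}$.

### Splitting at a cut

In binary notation, every natural number is the sum of a number with at most $n$ digits and a number whose lowest $n$ digits vanish. The first lemma is an analogue for every presentation. Its proof uses Ruzsa's covering argument. Additive combinatorics was brought to this subject in [T], and the statement is in the spirit of decompositions of groups definable in two orthogonal sorts [BM].

**Lemma 2.1.** *One can compute a constant $K$ with the following property. For each $n$ there are words $p_{n,1},\dots,p_{n,K}\in\Sigma^n$ such that every $x\in G$ is a sum $a+b$, where $a\in G_{n+K}$ and $b\in G$ begins with some $p_{n,j}$.*

*Proof.* Let $q$ bound the number of states of $\mathcal M$ and of an automaton for the set $G$. Fix $n$, and let "prefix" mean prefix of length $n$. We first observe:

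$(*)$ *If the prefixes of two entries of a solution of $x+y=z$ are prescribed, the third entry has at most $q$ possible prefixes.*

Indeed, suppose two such solutions lead $\mathcal M$ to the same state after $n$ letters. Attach the suffixes of the first solution to the prefixes of the second. The result is a solution that agrees with the first in two entries, hence in all three. So the third prefixes coincide.

For each prefix of an element of $G$, choose one element of $G_{n+q}$ with that prefix. Let $A$ be the set of chosen elements. For each state of the automaton for $G$ reached by such a prefix, choose one prefix reaching it. Let $B$ be the set of all elements of $G$ with one of these at most $q$ prefixes.

An element of $G$ is determined by its prefix together with the element of $B$ obtained by replacing that prefix by the chosen one for its state. Thus $|G_m|\le |A|\,|B\cap G_m|$ for $m\ge n$.

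By $(*)$, a given $x$ has at most $q^2$ representations $a+b$ with $a\in A$ and $b\in B$, because $a$ is determined by its prefix. Hence
$$|A+(B\cap G_m)|\ge |G_m|/q^2 .$$

Suppose the sets $g_i+A+B$, for $1\le i\le s$, are pairwise disjoint. For large $m$, all the sets $g_i+A+(B\cap G_m)$ lie in $G_{m+q}$. So $s|G_m|\le q^2|G_{m+q}|$ for all large $m$. Since $|G_m|\le|\Sigma|^m$, this forces $s\le q^2|\Sigma|^q$.

Take a maximal such family. Every set $x+A+B$ meets one of its members, so
$$G=\bigcup_{i\le s}\bigl((A-A)+(g_i+B-B)\bigr).$$
We have $A-A\subseteq G_{n+2q}$. By $(*)$, the set $B-B$ has at most $q^3$ prefixes, and $g_i+B-B$ has at most $q^4$. So $K=q^6|\Sigma|^q$ works. ∎

**Lemma 2.2.** *One can compute finite colourings $\lambda$ of $\Sigma^*$ and $\rho$ of $\Omega$, with regular colour classes, that have the following property. Suppose that $uv\in G$, $|u|=|u'|$, $\lambda(u)=\lambda(u')$ and $\rho(v)=\rho(v')$. Then $u'v$, $uv'$ and $u'v'$ lie in $G$, and*
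$$(uv)-(uv')=(u'v)-(u'v').$$

*Proof.* For each $n$, take the lexicographically least tuple $(p_{n,j})_j$ satisfying Lemma 2.1. By (F1), the set of these tuples is regular. For $u\in\Sigma^n$ and $v\in\Omega$, put
$$\lambda(u)=\{(j,s): \mathcal M\text{ reaches state }s\text{ on }(\alpha,p_{n,j},u)\text{ for some }\alpha\in\Sigma^n\},$$
$$\rho(v)=\{(s,z):\operatorname{len}(z)\le K,\ \mathcal M\text{ accepts }(z,\beta,v)\text{ from }s\text{ for some }\beta\in\Omega\}.$$
These colourings are finite, and their classes are effectively regular.

Write $uv=(\alpha z)+(p\beta)$ as in Lemma 2.1, with $p=p_{n,j}$ and $|\alpha|=|u|=n$. Let $s$ be the state reached on $(\alpha,p,u)$. Since $(j,s)\in\lambda(u')$, some triple $(\alpha',p,u')$ also reaches $s$. Since $(s,z)\in\rho(v')$, some triple $(z,\beta',v')$ is accepted from $s$. Joining the runs gives four equations in $G$:
$$uv=(\alpha z)+(p\beta),\qquad uv'=(\alpha z)+(p\beta'),$$
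$$u'v=(\alpha' z)+(p\beta),\qquad u'v'=(\alpha' z)+(p\beta').$$
Both differences in the statement equal $(p\beta)-(p\beta')$. ∎

### Digits

We regard elements of $\mathbb Z[t]^k$ with coefficients in a fixed finite subset of $\mathbb Z^k$ as words, with $0$ as the blank.

**Lemma 2.3.** *One can compute $k$ and an automatic map $\sigma:G\to\mathbb Z[t]^k$, with coefficients in $\{0,1\}^k$, such that $\pi\sigma=\mathrm{id}_G$ for some group homomorphism $\pi:\mathbb Z[t]^k\to G$.*

*Proof.* Put $v\equiv v'$ if $\rho(wv)=\rho(wv')$ for all $w\in\Sigma^*$. This equivalence has finitely many classes, which are effectively regular, and it is preserved by prefixing a letter. Choose a representative $\bar v$ for the class of each $v$, with $\diamond^\omega$ representing its own class.

For $x\in G$, put
$$x^{(n)}=x_{<n}\,\overline{x_{\ge n}},\qquad \delta_n(x)=\bigl(\lambda(x_{<n}),\,x_n,\,\overline{x_{\ge n+1}}\bigr).$$
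The symbols $\delta_n(x)$ range over a finite set $\Delta$. By Lemma 2.2, $x^{(n)}\in G$. Also $x^{(n)}=x$ for $n\ge\operatorname{len}(x)$.

With $v=x_n\overline{x_{\ge n+1}}$, we have
$$x^{(n+1)}-x^{(n)}=(x_{<n}v)-(x_{<n}\bar v).$$
By Lemma 2.2, this difference depends only on $n$ and $\delta_n(x)$. For $n\ge1$, call it $d_n(\delta_n(x))$. The element $x^{(1)}$ depends only on $\delta_0(x)$; call it $d_0(\delta_0(x))$. Set $d_n(\delta)=0$ for pairs $(n,\delta)$ that never occur. Telescoping gives
$$x=\sum_{n=0}^{\operatorname{len}(x)}d_n(\delta_n(x)).$$

Let $k=|\Delta|$, and let $(e_\delta)$ be the standard basis of $\mathbb Z^k$. Define
$$\sigma(x)=\sum_{n=0}^{\operatorname{len}(x)}t^ne_{\delta_n(x)},\qquad \pi(t^ne_\delta)=d_n(\delta).$$
The map $\sigma$ is automatic because the classes of $\lambda$ and $\equiv$ are regular. ∎

**Lemma 2.4.** *Let $R\subseteq\mathbb Z[t]^k$ be a nonempty regular set. One can compute $P_0\ge1$ and, for any positive multiple $P$ of $P_0$, finite sets $D,E$ such that*
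$$R\subseteq E+\mathbb Z[t^P]D,\qquad \langle R\rangle=\langle E\rangle+\mathbb Z[t^P]D.$$

Here $\langle\cdot\rangle$ denotes the generated subgroup, and $\mathbb Z[t^P]D$ the generated submodule.

*Proof.* Take an automaton for $R$. For each state $s$ from which acceptance is possible, choose an accepted continuation $v_s\in\mathbb Z[t]^k$, taking $v_s=0$ if $s$ is accepting. Let $Q_n$ be the set of such states reachable in exactly $n$ steps. Compute $n_0$ and $P_0$ with $Q_{n+P_0}=Q_n$ for all $n\ge n_0$.

For $f\in R$ with run $s_0,s_1,\dots$, put $f^{(n)}=f_{<n}+t^nv_{s_n}\in R$. Then $f^{(n)}=f$ for large $n$, and
$$f^{(n+1)}-f^{(n)}=t^n(f_n+tv_{s_{n+1}}-v_{s_n}).$$

Let $E=\{f^{(n_0)}:f\in R\}$, a finite subset of $R$. Let $D$ consist of the polynomials $t^n(a+tv_{s'}-v_s)$, where $n_0\le n<n_0+P$ and the letter $a$ leads from $s\in Q_n$ to $s'\in Q_{n+1}$. Telescoping gives the stated inclusion. By periodicity, every element of $t^{jP}D$, for $j\ge0$, is a difference of two elements of $R$. This gives the equality. ∎

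**Theorem 2.5 (Linearisation).** *Let $\sigma,\pi$ be as in Lemma 2.3. One can compute $P\ge1$ and finite sets $D_0,E_0,D_1,E_1\subseteq\mathbb Z[t]^k$ such that, with $T=t^P$:*

- *(a) $\langle\sigma(G)\rangle=\langle E_0\rangle+\mathbb Z[T]D_0$;*
- *(b) $\langle\sigma(G)\rangle\cap\ker\pi=\langle E_1\rangle+\mathbb Z[T]D_1$;*
- *(c) $\sigma(x)+\sigma(y)-\sigma(x+y)\in E_1+\mathbb Z[T]D_1$ for all $x,y\in G$.*

*Proof.* Apply Lemma 2.4, with a common $P$, to the regular sets
$$R_0=\sigma(G),\qquad R_1=\{\sigma(x)+\sigma(y)-\sigma(x+y):x,y\in G\}.$$
This gives (a) and (c). For (b), note that $\pi$ vanishes on $R_1$ and that $\sigma$ is a homomorphism modulo $\langle R_1\rangle$. So every $f\in\langle R_0\rangle$ is congruent to $\sigma(\pi f)$ modulo $\langle R_1\rangle$. Hence $\langle R_0\rangle\cap\ker\pi=\langle R_1\rangle$. ∎

From now on we write
$$M=\mathbb Z[t]^k/\mathbb Z[T]D_1.$$
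This is an explicitly finitely presented $\mathbb Z[T]$-module, and $\pi$ factors through it.

## 3. The classification

### Groups of algebraic type

We use the classical local description of torsion-free groups of finite rank, which goes back to Kurosh and Mal'cev (see [Fu]).

Let $W$ be a finite-dimensional rational vector space. A *lattice* in $W$ is a finitely generated subgroup spanning $W$. For a subgroup $X\subseteq W$, write $X_p=X\otimes\mathbb Z_p\subseteq W_p=W\otimes\mathbb Q_p$. If $X$ contains a lattice $\Lambda$, primary decomposition gives
$$X/\Lambda=\bigoplus_pX_p/\Lambda_p\ \subseteq\ \bigoplus_pW_p/\Lambda_p=W/\Lambda. \tag{1}$$

A *description* of $X$ consists of a lattice $\Lambda\subseteq X$ and algebraic subspaces $V_p\subseteq W_p$, almost all zero, such that $X_p=\Lambda_p+V_p$ for all $p$. If a description exists, we say that $X$ is *of algebraic type*. In that case:

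- a basis of $\Lambda$ identifies $X$ with $H(V)$;
- $X/\Lambda\cong\bigoplus_p\mathbb Z(p^\infty)^{\dim V_p}$;
- $V_p$ is the largest subspace contained in $X_p$;
- $\Lambda$ may be replaced by any larger lattice in $X$.

For algorithmic purposes, an algebraic element of $\mathbb Q_p$ is given by its minimal polynomial and an approximation that isolates it. These elements form a computable field with a computable valuation.

**Lemma 3.1.**

- *(a) Let $A$ be an endomorphism of $W$ and $D\subseteq W$ a finite set. If $X=\mathbb Z[A]D$ spans $W$, then $X$ is of algebraic type.*
- *(b) Algebraic type is preserved by finite direct sums, by images under surjective linear maps, and by intersection with a subspace $W'\subseteq W$ (taken as the new ambient space).*
- *(c) Descriptions in (a) and (b) can be computed. Membership in a described group and equality of described groups are decidable.*

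*Proof.* (a) By Cayley–Hamilton, $\Lambda=\langle A^jD:0\le j<\dim W\rangle$ is a lattice. Factor the characteristic polynomial of $A$ over $\mathbb Q_p$ into monic factors $\chi^+\chi^-$, whose roots have $p$-adic absolute value $>1$ and $\le1$ respectively. Both factors have algebraic coefficients, and $\chi^+=1$ unless $p$ divides a denominator of the characteristic polynomial. Put $V_p=\ker\chi^+(A)$.

The monic polynomial $\chi^-$ has coefficients in $\mathbb Z_p$, and $\chi^-(A)$ annihilates $W_p/V_p$. Hence $X_p\subseteq\Lambda_p+V_p$. Conversely, for $v\in V_p$ we have $(A|_{V_p})^{-n}v\to0$. So $v\in A^n\Lambda_p\subseteq X_p$ for large $n$.

(b) Direct sums are clear. The image under $\phi$ is described by $\phi\Lambda$ and the spaces $\phi V_p$.

Let $Y=X\cap W'$ and $V'_p=V_p\cap W'_p$. Since $\mathbb Z_p$ is flat, $Y_p=X_p\cap W'_p$. So $Y_p/V'_p$ embeds in $X_p/V_p$ and is finitely generated over $\mathbb Z_p$. If $V_p=0$, then $Y_p=(\Lambda\cap W')_p$. Only finitely many other primes remain, so any sufficiently large lattice $\Lambda'\subseteq Y$ satisfies $Y_p=\Lambda'_p+V'_p$ for all $p$.

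(c) Gaussian elimination with pivots of least valuation converts between generators of $\Lambda_p+V_p$ and a definition of it by conditions $f_i(w)\in\mathbb Z_p$, where the $f_i$ are algebraic linear forms. So these modules can be compared and intersected with subspaces. Only finitely many known primes are involved in each comparison. The lattice $\Lambda'$ in (b) can therefore be found by search, and the other constructions are explicit. ∎

A linear recurrence sequence in $\mathbb Q^r$ has the form $\phi(A^nw)$ with $\phi$ linear. By Lemma 3.1, its terms generate a group isomorphic to some $H(V)$.

### Proof of Theorem A: necessity

Let $G$ be word automatic, and apply Theorem 2.5. We keep track of computability for use in §5.

Smith normal form over $\mathbb Q[T]$ gives an explicit isomorphism $M\otimes\mathbb Q\cong M'\otimes\mathbb Q$, where $M'=\bigoplus_i\mathbb Z[T]/(f_i)$ and each $f_i$ is primitive or zero. By Gauss's lemma, $M'$ is torsion-free as a group. Clearing denominators gives maps $M\to M'\to M$ whose composite is multiplication by an integer $e_1\ge1$. Thus $e_1$ annihilates the torsion subgroup of $M$.

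Let $X$ and $F$ be the images of $\langle\sigma(G)\rangle$ and $\langle E_1\rangle$ in $M\otimes\mathbb Q$. By Theorem 2.5(b), there is a surjection $G\to X/F$ whose kernel is annihilated by $e_1$. The group $G$ has finite rank by (F3), and $F$ is finitely generated. So $W=\mathbb QX$ is finite-dimensional.

Let $N\subseteq X$ be the image of $\mathbb Z[T]D_0$. Then $T$ acts on the finite-dimensional space $\mathbb QN$. By Theorem 2.5(a), $X$ is a linear image of $\mathbb Z^{E_0}\oplus N$. Lemma 3.1 now gives descriptions of $X$, of its image $H$ in $W/\mathbb QF$, and of $Y=X\cap\mathbb QF$.

We have $G/G_{\rm tor}\cong H$, and $G_{\rm tor}$ maps onto $Y/F$ with kernel annihilated by $e_1$. Take a description of $Y$ whose lattice $\Lambda$ contains $F$. Let $e\ge1$ be any multiple of $e_1[\Lambda:F]$ that is divisible by the finitely many primes occurring in $Y/\Lambda$.

The kernel of $G_{\rm tor}\to Y/\Lambda$ is annihilated by $e$. So $C=eG_{\rm tor}$ is a quotient of $Y/\Lambda$, and is therefore a finite direct sum of Prüfer groups. As $C$ is divisible, $G=C\oplus G'$. The torsion subgroup $B$ of $G'$ satisfies $eB=0$. By the Baer–Fomin theorem [Fu], the torsion subgroup of an abelian group is a direct summand whenever it has bounded exponent. Hence
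$$G\cong B\oplus C\oplus H,\qquad eB=0,\qquad\text{every prime occurring in }C\text{ divides }e. \tag{2}$$
Both $e$ and a description of $H$ have been computed from the presentation. ∎

### Proof of Theorem A: sufficiency

A countable group of bounded exponent is a finite direct sum of groups $(\mathbb Z/n)^{(\nu)}$ with $\nu\le\omega$. These are presented by letterwise addition. Prüfer groups are presented by base-$p$ fractions, and finite direct sums by parallel tracks. It remains to present $H=H(V)$.

**Generators.** For each nonzero $V_p$, choose a basis of vectors whose coordinates are algebraic integers. Consider one basis vector $v\in V_p$. Its coordinates lie in a number field $K\subset\mathbb Q_p$. This inclusion determines a prime $\mathfrak p$ of $K$ with $K_{\mathfrak p}=\mathbb Q_p$.

By Minkowski's theorem, the fractional ideals $\mathfrak p^{-j}$, for large $j$, contain nonzero elements whose complex conjugates are all as small as we wish. Choose such an element $\gamma$ so that its conjugates have modulus less than $1$ and its minimal polynomial $x^h+\sum_{j<h}a_jx^j$ satisfies $\sum|a_j|<1$. The element $\gamma$ is integral away from $\mathfrak p$, so the product formula gives $|\gamma|_p>1$.

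For $z\in\mathbb Z[\gamma]$, put $\tau(z)=\operatorname{Tr}_{K/\mathbb Q}(zv)\in\mathbb Q^r$, taking the trace in each coordinate. The trace is the sum of the local traces above any given prime. Hence
$$\tau(z)\in zv+\mathbb Z_p^r,\qquad \tau(z)\in\mathbb Z_\ell^r\quad(\ell\ne p). \tag{3}$$
Also, $\mathbb Z[\gamma]$ is an unbounded subgroup of $\mathbb Q_p$, so it maps onto $\mathbb Q_p/\mathbb Z_p$.

Do this for all the basis vectors, obtaining finitely many tuples $(p_i,v_i,\gamma_i,\tau_i)$. By (1) and (3), $H$ consists exactly of the finite sums
$$y+\sum_i\tau_i\Bigl(\sum_{n\ge0}c_{i,n}\gamma_i^n\Bigr),\qquad y\in\mathbb Z^r,\quad c_{i,n}\in\mathbb Z. \tag{4}$$
In particular, $H$ is generated by finitely many linear recurrence sequences, and hence by a single one obtained by interleaving them. This completes the last assertion of Theorem A.

**Bounded digits.** Choose $b\ge1$ so that, for each tuple, all $ba_j$ are integers and $b\tau(\gamma^n)\in\mathbb Z^r$ for $n<h$. For a given element of $H$, take a representation (4) minimising $\sum|c_{i,n}|$.

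Then $|c_{i,n}|<b$ throughout. Otherwise we could decrease the sum, either by moving $\pm b\tau(\gamma^n)$ into $y$ when $n<h$, or by using $b\gamma^n=-\sum_jba_j\gamma^{n-h+j}$ when $n\ge h$.

We take as names all expressions (4) with $|c_{i,n}|<b$. The vector $y$ is written in signed binary, and the digit sequences are written on parallel tracks.

**Regularity.** Both equality and addition reduce to an equation
$$y+\sum_i\tau_i(z_i)=0,\qquad z_i=\sum_nc_{i,n}\gamma_i^n,\qquad |c_{i,n}|\le3b,$$
in which $y$ and the digits are automatic functions of the names involved.

If the equation holds, (3) gives $\sum_{p_i=p}z_iv_i\in\mathbb Z_p^r$ for each $p$. By linear independence, each $|z_i|_{p_i}$ is bounded by a constant. Moreover, $z_i$ is integral at the other primes of its field, and its complex conjugates are bounded by geometric series. So only finitely many tuples $(y,(z_i))$ are possible.

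It therefore suffices to recognise the condition $\sum c_n\gamma^n=\zeta$ for a fixed $\zeta\in K$ and bounded digits. We use the usual carry automaton (cf. [Fr]). Put $\zeta_0=\zeta$ and $\zeta_{n+1}=(\zeta_n-c_n)/\gamma$. The condition holds exactly when the final carry is $0$.

By induction, $|\zeta_n|_p\le\max(1,|\zeta|_p)$. On a successful run, $\zeta_n=\sum_{j\ge n}c_j\gamma^{j-n}$ is also integral away from $\mathfrak p$ and has bounded complex conjugates. So only finitely many carries occur on successful runs. These carries, with a rejecting sink, are the states of the required automaton. ∎

### Two consequences

**Corollary 3.2.** *For $\alpha\in\mathbb Z_p$, the group*
$$H_\alpha=\{(x,y)\in\mathbb Z[1/p]^2:y-\alpha x\in\mathbb Z_p\}$$
*is word automatic if and only if $\alpha$ is algebraic. In particular, $\mathbb Z[1/p]^2$ has indecomposable word automatic subgroups of rank two.*

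*Proof.* The largest subspace in $(H_\alpha)_p$ is $\mathbb Q_p(1,\alpha)$. Isomorphisms are induced by rational linear maps, so Theorem A gives the first claim. A decomposition into two groups of rank one would force this line to be rational. Thus any irrational algebraic $\alpha\in\mathbb Z_p$ gives the second claim. ∎

**Corollary 3.3.** *Every torsion-free word automatic group, abelian or not, has a subgroup of finite index isomorphic to some $H(V)$.*

*Proof.* By Nies and Thomas [NT], each finitely generated subgroup $L$ has a normal subgroup $\mathbb Z^r$ of finite index. By (F3), $r$ is bounded. The centraliser $A(L)$ of this subgroup in $L$ consists of the elements whose centraliser in $L$ has finite index. Its derived subgroup is finite by Schur's theorem, hence trivial. Its index is bounded independently of $L$, since $L/A(L)$ is a finite subgroup of $\mathrm{GL}_r(\mathbb Z)$.

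Choose $L_0$ with $r$ maximal. Every finitely generated $L\supseteq L_0$ contains $L_0$ with finite index, so the centraliser of $A(L_0)$ in $L$ is $A(L)$. Hence the centraliser of $A(L_0)$ in the whole group is abelian of finite index. It is regular because $A(L_0)$ is finitely generated. Now apply Theorem A. ∎

## 4. The presentations of the integers

We prove Theorem C. Fix a presentation of $G=\mathbb Z$ and apply Theorem 2.5. We work with images in $M\otimes\mathbb R$, on which $T$ acts linearly and $\pi$ is a real linear functional.

**Step 1: the digit expansions stay near a line.** By Theorem 2.5(c), the real span $W$ of $\sigma(\mathbb Z)$ is spanned by $\sigma(1)$ and $E_1$, so it is finite-dimensional. Fix a norm on it. Again by (c), $\|\sigma(x)+\sigma(y)-\sigma(x+y)\|$ is bounded.

It follows that $\lim_j2^{-j}\sigma(2^jx)$ exists, is additive in $x$, and lies within a bounded distance of $\sigma(x)$. So for some $\xi\in W$,
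$$\sigma(x)=x\xi+O(1). \tag{5}$$
Applying $\pi$ shows that $\pi(\xi)=1$.

**Step 2: a sequence of place values.** By (F2) and (F3), the regular language $\sigma(\mathbb Z)$ has exponential growth. A trim automaton in which no state has two different loops of equal length accepts a language of polynomial growth. Hence there are words $u,w$ and distinct words $\beta_0,\beta_1$ of a common length $h$ such that
$$u\{\beta_0,\beta_1\}^*w\subseteq\sigma(\mathbb Z).$$
Replacing the $\beta_i$ by powers, we may assume that $P$ divides $h$.

Put $S=t^h$, which is a power of $T$. Put $\delta=t^{|u|}(\beta_1-\beta_0)$ and $a_n=\pi(S^n\delta)\in\mathbb Z$. For $\varepsilon\in\{0,1\}^m$, define the integer $x_\varepsilon$ by $\sigma(x_\varepsilon)=u\beta_{\varepsilon_0}\cdots\beta_{\varepsilon_{m-1}}w$. Then
$$\sum_{n<m}\varepsilon_nS^n\delta=\sigma(x_\varepsilon)-\sigma(x_{0^m}),\qquad \sum_{n<m}\varepsilon_na_n=x_\varepsilon-x_{0^m}. \tag{6}$$
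The $2^m$ integers $x_\varepsilon$ are distinct, so $(a_n)$ is unbounded.

**Step 3: the place values grow like powers of a Pisot number.** Put $\eta_n=S^n\delta-a_n\xi\in W$. By (5) and (6), all finite subsums of $\sum\eta_n$ lie in one bounded set. Considering positive and negative terms in each coordinate gives $\sum\|\eta_n\|<\infty$.

In the finite-dimensional space $W+SW$ we have
$$a_{n+1}\xi+\eta_{n+1}=a_nS\xi+S\eta_n.$$
Thus $a_nS\xi$ is bounded modulo $\mathbb R\xi$. As $(a_n)$ is unbounded, $S\xi=\theta\xi$ for some real $\theta$. Applying $\pi$ shows that the numbers $r_n=a_{n+1}-\theta a_n=\pi(S\eta_n)$ are absolutely summable.

If $|\theta|\le1$, then $(a_n)$ would be bounded. So $|\theta|>1$, the limit $c=\lim a_n\theta^{-n}$ exists, and $c\theta^n-a_n=\sum_{j\ge n}r_j\theta^{n-j-1}$. Consequently
$$\sum_n|a_n-c\theta^n|<\infty,\qquad c\ne0. \tag{7}$$
Replacing $a_n,\theta,h$ by $a_{2n},\theta^2,2h$, we may assume $\theta>1$.

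Pisot's theorem [Ca, Chapter VIII] says that if $\theta>1$, $c\ne0$ and $\sum_n\operatorname{dist}(c\theta^n,\mathbb Z)^2<\infty$, then $\theta$ is a Pisot number. It applies by (7).

**Step 4: conversion to a Pisot system.** Call an integer sequence $(b_n)$ *admissible with step $d$* if $\varepsilon\mapsto\sum\varepsilon_nb_n$ is an automatic function into our presentation. Here $\varepsilon$ is a finitely supported binary sequence, written with $\varepsilon_n$ at position $dn$ and zeros elsewhere. Since addition is automatic, the same then holds for digits from any finite set of integers.

By (6), the sequence $(a_n)$ is admissible with step $h$: the words $\sigma(x_\varepsilon)$ and $\sigma(x_{0^m})$ are automatic functions of $\varepsilon$, and $\sigma^{-1}$ is automatic. Admissibility with a given step is preserved by dropping initial terms, by integer linear combinations, and by exact division by a positive integer. Also, $(a_{jn})_n$ is admissible with step $jh$.

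Let $U$ be a Pisot system for $\theta^j$, and let $f$ be the minimal polynomial of $\theta^j$. Apply $f$, evaluated at the shift operator, to $(a_{jn})_n$. By (7), the result is an integer sequence tending to zero. So a tail of $(a_{jn})_n$ is a nonzero solution of the recurrence with polynomial $f$.

The rational solutions of this recurrence form a one-dimensional vector space over the field $\mathbb Q[x]/(f)$, where $x$ acts as the shift. Hence $U$ is a rational linear combination of shifts of this tail. Therefore $U$ is admissible with step $jh$.

Such systems exist for all large $j$. Indeed, every nonzero integer solution of the recurrence for $\theta$ equals $c'\theta^n+o(1)$ with $c'\ne0$. There is a solution $(b_n)$ with $b_0=1$ and $c'>0$. In degree one, take $\theta^n$. In higher degree, adjust any solution starting with $1$ by a multiple of a nonzero solution starting with $0$. For large $j$, the sequence $(b_{jn})_n$ is strictly increasing and is a Pisot system for $\theta^j$.

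**Step 5: conclusion.** The ratios $U_{n+1}/U_n$ are bounded, so greedy expansions use digits from a fixed set $\{0,\dots,b\}$. The image of all finite strings of these digits under the automatic evaluation map is exactly $\mathbb N$. Thus $\mathbb N$ is regular, and so is $<$. This proves (1) of Theorem C.

The greedy expansion of $x$ is its largest expansion with these digits, when expansions are compared at the highest position where they differ. By (F1), the map from $x\in\mathbb N$ to its greedy expansion, written with step $jh$, is automatic and has an automatic inverse. Inserting or deleting the spacing zeros preserves regularity of relations. This proves (2).

Applying (F2) in both directions gives
$$\operatorname{len}(x)=h\log x/\log\theta+O(1)\qquad(x\ge1).$$
Negation is an automatic involution, so (3) follows. ∎

Conversely, every Pisot system gives an automatic presentation of addition [Fr, BH]. The next corollary therefore identifies the presentations of $(\mathbb Z,+)$, up to having the same regular relations, with the Pisot numbers, up to having a common power.

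**Corollary 4.1.** *Consider two automatic presentations of $(\mathbb Z,+)$, with Pisot numbers $\theta$ and $\theta'$ as in Theorem C. If $\theta^i=\theta'^j$ for some $i,j\ge1$, they have the same regular relations. Otherwise, the relations regular in both are exactly those definable in $(\mathbb Z,+,<)$, and each presentation has further regular relations.*

*Proof.* By Theorem C(1), we may split relations by signs and work on $\mathbb N$. In the first case, apply Theorem C(2) to a Pisot system for a common power. In the second case, apply the theorem of Bès [B]: a relation recognisable in Pisot systems for two multiplicatively independent Pisot numbers is definable in $(\mathbb N,+)$. Finally, the set $\{U_n:n\ge0\}$ is $U$-recognisable but not ultimately periodic, so it is not definable. ∎

## 5. The isomorphism problem

We prove Theorem B. Given presentations of $G$ and $G'$, compute a common integer $e$ and descriptions of $H$ and $H'$ as in (2). The groups are isomorphic exactly when their torsion subgroups are isomorphic and $H\cong H'$.

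### The torsion subgroups

Write $A[n]$ for the subgroup of $A$ annihilated by $n$. The subgroup $A=G[e^2]\cong B\oplus C[e^2]$ is definable in $G$. Its number of cyclic summands of order $p^{j+1}$ is
$$\dim_{\mathbb F_p}\,(p^jA)[p]/(p^{j+1}A)[p].$$
This number, finite or infinite, can be computed from a regular set of coset representatives. The summands of order dividing $e$ make up $B$. The others correspond to the Prüfer summands of $C$. So we can compute the isomorphism type of $G_{\rm tor}$, and likewise that of $G'_{\rm tor}$.

### The torsion-free parts

A related problem for stationary inductive limits was solved in [BJKR]. We use two classical theorems. An *order* in a finite-dimensional $\mathbb Q$-algebra is a unital subring that is a lattice.

- **Jordan–Zassenhaus** [R, §26]. An order in a semisimple $\mathbb Q$-algebra has only finitely many isomorphism classes of modules that are free of a given finite rank over $\mathbb Z$.
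- **Grunewald–Segal** [GS]. Simultaneous conjugacy of two finite tuples of integer matrices under $\mathrm{GL}_d(\mathbb Z)$ is decidable. Hence isomorphism of such modules is decidable.

**Reduction to an ideal.** We may assume that $H$ and $H'$ both span $\mathbb Q^r$, with $r\ge1$. Let $(\Lambda,V)$ and $(\Lambda',V')$ describe them. An isomorphism is a matrix $g\in\mathrm{GL}_r(\mathbb Q)$ with $gH=H'$, and it must satisfy $gV_p=V'_p$ for all $p$.

The conditions $gV_p\subseteq V'_p$ define a computable rational space of matrices. We reject if $\dim V_p\ne\dim V'_p$ for some $p$, or if the determinant vanishes identically on this space. Otherwise we find an invertible matrix in it. After transforming and scaling $H'$, we may assume that $V'=V$ and $nH\subseteq H'\subseteq H$ for some $n\ge1$.

Let $m$ be the product of the primes with $V_p\ne0$. Let $\mathcal A$ be the algebra of rational matrices preserving every $V_p$. Put
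$$O=\{g\in\mathcal A:g\Lambda\subseteq\Lambda\},\quad R=\{g\in\mathcal A:g\Lambda\subseteq H\},\quad I=\{g\in\mathcal A:g\Lambda\subseteq H'\}.$$
Then $O$ is an order, $R=\operatorname{End}(H)$, and $I=\operatorname{Hom}(H,H')$ is a right ideal of $R$. Moreover,
$$O\subseteq R\subseteq O[1/m],\qquad nR\subseteq I.$$
Evaluation on a basis of $\Lambda$ identifies $R$ with $\mathcal A\cap H^r$ and $I$ with $\mathcal A\cap H'^r$. So Lemma 3.1 gives descriptions of both.

Compute the nilpotent radical $J$ of $\mathcal A$, which is the kernel of its trace form. Bars will denote images in the semisimple algebra $\bar{\mathcal A}=\mathcal A/J$.

**Lemma 5.1.** *One can decide whether $\bar I=a\bar R$ for some $a\in\bar{\mathcal A}^\times$.*

*Proof.* Form an undirected graph whose vertices are the lattices $L\subseteq\bar{\mathcal A}$ with $L\bar O=L$. Join $L$ and $L'$ when
$$mL'\subseteq L\subseteq L'\quad\text{and}\quad L\bar R=L'\bar R.$$
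Here $L\bar R$ is the right $\bar R$-module generated by $L$. It is a linear image of a finite direct power of $\bar R$. So by Lemma 3.1, the finitely many neighbours of any vertex can be computed.

Two vertices are connected exactly when they generate the same $\bar R$-module. Indeed, suppose $L\bar R=L'\bar R$, and put $L''=L+L'$. Then $L''\subseteq L\bar R\subseteq L[1/m]$. So the lattices $L+m^jL''$, for $j=0,1,\dots$, form a finite path from $L''$ to $L$. Similarly, $L''$ is connected to $L'$.

The group $\bar{\mathcal A}^\times$ acts on the graph by left multiplication. Two vertices lie in the same orbit exactly when they are isomorphic as right $\bar O$-modules. By the two quoted theorems, there are finitely many orbits, and we can test whether two vertices lie in the same one.

The group $R$ is torsion-free of finite rank, so $R/nR$ is finite. Thus $I$ is generated as a right ideal by $n$ and finitely many further elements. Hence some vertex $L_0$ satisfies $L_0\bar R=\bar I$, and we find one by search.

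Explore the graph from $L_0$, keeping and expanding a vertex only if its orbit is new. This process terminates. Since the action preserves edges, it finds exactly the orbits that meet the component of $L_0$. Finally, $\bar I=a\bar R$ holds exactly when $a\bar O$ lies in that component. So it suffices to check whether the orbit of $\bar O$ was found. ∎

**Completion of the algorithm.** If $g_0:H\to H'$ is an isomorphism, then $I=g_0R$. So we reject if the test of Lemma 5.1 fails. Otherwise, we search for $g\in I$ such that $\bar g$ is invertible and $\bar g\bar R=\bar I$. Such a $g$ exists, and it is invertible because $J$ is nilpotent. We accept exactly when $gH=H'$, which is decidable by Lemma 3.1.

It remains to check that this last test succeeds whenever an isomorphism $g_0$ exists. Write $g=g_0a$ with $a\in R$. Then $\bar a\bar R=\bar R$, so $aa'=1+z$ for some $a'\in R$ and $z\in R\cap J$. Since $z$ is nilpotent, $1+z$ is invertible in $R$. So the inverse matrix $a'(1+z)^{-1}$ of $a$ lies in $R$. Hence $aH=H$ and $gH=H'$. This proves Theorem B. ∎
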